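\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\Oc{\mathcal O}\def\Ec{\mathcal E}\def\Sc{\mathcal S}\def\Mc{\mathcal M}
\def\Fla{\mathcal F_{\boldsymbol\lambda}}\def\Hs{\mathsf H}
\def\ii{\mathbf i}\def\ep{\epsilon}\def\ph{\varphi}\def\ox{\otimes}\def\der{\partial}
\def\Gh{\widehat\Gamma}\def\Ph{\widehat\Psi}
\def\Ch{\operatorname{Ch}}\def\Gr{\operatorname{Gr}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\begin{document}

\title[Stokes bases for a partial flag variety]
{Stokes bases, exceptional collections, and Gamma conjecture II for a partial flag variety}
\author{Claude}
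\date{Autonomous unpublished manuscript}

\begin{abstract}
Tarasov and Varchenko solved the equivariant quantum differential equations of a partial flag variety by hypergeometric functions labeled by $K$-theory classes. We show that every Stokes basis consists of the solutions labeled by a full exceptional collection, and that the Stokes matrix is the Gram matrix of this collection. In particular, Gamma conjecture II holds for all partial flag varieties of type $A$.

These facts come from a product formula for the Stokes bases of a Fano manifold fibered in Grassmannians or quadrics. The formula shows that the conjecture passes from the base to the total space. It also proves the conjecture for the complete flag varieties of all classical groups and of $G_2$.
\end{abstract}

\maketitle

{\small\noindent{\it Key words\/}: quantum differential equations, Stokes bases, exceptional collections, Gamma conjecture II.

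\noindent{\it Mathematics Subject Classification\/}: 14N35, 34M40, 14F08, 14M15.\par}

{\small\tableofcontents}

\section{Introduction}

The quantum differential equations of a Fano manifold have two distinguished kinds of solutions. At the regular singular point, the Gamma class attaches a solution to every $K$-theory class. At the irregular singular point, if the quantum cohomology is semisimple, asymptotic conditions single out the Stokes bases. B.\,Dubrovin's conjecture \cite{D1}, refined in \cite{GGI} under the name of Gamma conjecture II and independently in \cite{CDG1}, predicts that a Stokes basis is attached to a full exceptional collection.

Gamma conjecture II has been proved for projective spaces and Grassmannians \cite{GGI,CDG1}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK}, del Pezzo surfaces \cite{HKLSu}, Milnor hypersurfaces \cite{HKLSo}, and the fourfold $\PP_{Q^3}(\Oc\oplus\Oc(1))$ \cite{Li}. The equivariant version is known for projective spaces \cite{TV1,CV1} and Grassmannians \cite{CV2}. Among flag varieties of type $A$ with more than one step, the only ones in this list are the varieties of point--hyperplane flags.

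For an arbitrary partial flag variety $\Fla$, V.\,Tarasov and A.\,Varchenko \cite{TV2} constructed hypergeometric solutions labeled by $K$-theory, and proved that a basis of $K$-theory gives a basis of solutions. They anticipated applications to the Stokes phenomenon. In this paper we determine the Stokes bases in terms of their solutions.

Let $G=SL_n$, with equivariant parameters $z=(z_1,\dots,z_n)$, $\sum z_a=0$. For $E\in K_G(\Fla)$, let $\Psi_E(\tau;z)$, $\tau\in H^2(\Fla;\C)$, be the solution of \cite{TV2}, normalized as in Section \ref{secA}. Call $\tau$ {\it admissible\/} if the quantum cohomology at $\tau$ is semisimple and distinct eigenvalues of $c_1*_\tau$ have distinct imaginary parts. Let $\psi_a$ be the normalized idempotents, $u_a$ the eigenvalues of $c_1*_\tau$ on them, and $\mu$ the grading operator.

\begin{thm}\label{th1}
For any partial flag variety $\Fla$ the admissible points are dense. Let $\tau$ be admissible and $\im u_1\ge\im u_2\ge\cdots$. Then there are $\delta>0$ and a $G$-equivariant full exceptional collection $E_1,E_2,\dots$, obtained from Kapranov's collection by mutations and shifts, such that for all $z$ and $a$,
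\[
e^{ru_a}\,r^\mu\,\Psi_{E_a}(\tau+c_1\log r;z)\to\psi_a\qquad\text{as}\quad r\to\infty,\quad|\arg r|\le\pi/2+\delta .
\]
The Stokes matrix is the Gram matrix of the equivariant Euler form in this collection. In particular, Gamma conjecture II holds for $\Fla$.
\end{thm}

The mechanism is visible for complete flags in $\C^3$, which form a $\PP^1$-bundle $\pi$ over $\PP^2$. Write the quantum parameters as $q_1=s^2$, $q_2=t^3/s$. For $|t|\ll|s|$ the six eigenvalues are $\pm2s+3v+O(t^2/s)$, where $v^3=\pm t^3$. So each eigenvalue of the fiber is surrounded by a copy of the spectrum of the base, and the two copies are taken at different points, $t^3$ and $-t^3$. We show that, for suitable $\arg s$, the Stokes basis is labeled by the classes $\pi^*E$ and $\Oc_\pi(-1)\ox\pi^*E'$, where $E$ and $E'$ label the Stokes bases of $\PP^2$ at these two points.

Theorem \ref{product} is a product formula of this kind for any Fano manifold fibered in Grassmannians or quadrics. It has the following consequences.

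\begin{thm}\label{th2}
Let $X$ and $B$ be Fano manifolds, and let $X\to B$ be the Grassmann bundle of a vector bundle or the quadric bundle of a principal $GSpin$-bundle. If Gamma conjecture II holds for $B$ at a semisimple point of the small quantum cohomology, then the same is true for $X$. This also holds equivariantly for a simply connected semisimple group.
\end{thm}

\begin{thm}\label{th3}
{\rm(i)} Equivariant Gamma conjecture II holds for the complete flag varieties of types $B_n$, $C_n$, $D_n$, $G_2$.

{\rm(ii)} Let $G$ be a classical group and let the small quantum cohomology of $G/P$ be generically semisimple. Then every Stokes basis is labeled by a basis of $K_G(G/P)$ whose Gram matrix is unitriangular and equals the Stokes matrix.
\end{thm}

The precise meaning of the equivariant conjecture is given in Definition \ref{defG}. Theorem \ref{th2} contains the statements on Gamma conjecture II in \cite{HKLSo,Li}. We do not prove the conjecture for every $G/P$. In Theorem \ref{th3}(ii), which covers for instance Lagrangian Grassmannians and spinor varieties, we do not show that the classes lift to exceptional objects, and types $F_4$, $E_6$, $E_7$, $E_8$ are not treated.

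Several ingredients are known. Section \ref{secS} is an equivariant form of the theory in \cite{D2,GGI,CDG2}. The Stokes bases of Grassmannians are due to \cite{GGI,CV2}, and the nonequivariant ones of quadrics to \cite{HK}. We rederive them because we need their precise normalization. The degeneration of the quantum product in Section \ref{secprod} is a version of the filtration of Leung and Li \cite{LL} and of Hyvrier's product formula \cite{Hy}. Iritani and Koto \cite{IK} decomposed the quantum $D$-module of a projective bundle formally and raised the question of analytic compatibility with the Gamma class. Clusters of eigenvalues were used for Milnor hypersurfaces in \cite{HKLSo}. The new step is to compare two limits of solutions through an estimate that stays uniform as the clusters separate and is unaffected by colliding eigenvalues.

Section \ref{secQ} fixes the equations and Section \ref{secS} introduces Stokes bases. The fibers are treated in Section \ref{secF}. The product formula is proved in Section \ref{secP} and applied to flag varieties in Section \ref{secFl}. Two technical lemmas are proved in the appendices.

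\section{Equivariant quantum differential equations}\label{secQ}

\subsection{Notations}
Write $\ii=\sqrt{-1}$. Let $G$ be a simply connected semisimple group, possibly trivial, with Weyl group $W$, and let $z$ be a point of a Cartan subalgebra. Let $X$ be a Fano $G$-manifold of dimension $d$ without odd cohomology, and $c_1=c_1(X)$. A class in $H^{2k}$ is said to have degree $k$, and $\mu=\deg-d/2$.

Choose a homogeneous basis, containing $1$, of $H_G^*(X)$ over $\C[z]^W$. It identifies the specialization at any $z$ with $H^*(X)$. Since $\C[z]^W$ has no elements of degree one, $H^2_G(X)=H^2(X)$. For $\tau\in H^2(X)$ let
\[
\langle a_1,\dots,a_k\rangle_{\tau,z}=\sum_\beta e^{\tau\cdot\beta}\langle a_1,\dots,a_k\rangle_\beta
\]
be the finite sum of equivariant genus zero Gromov--Witten invariants. Let $*_{\tau,z}$ be the small quantum product and $(\,,)_z$ the Poincar\'e pairing. We omit $z$ when $z=0$. For $D\in H^2(X)$,
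\begin{equation}\label{hom}
D*_{\tau,z}=D*_\tau+O(|z|^2),\qquad
r^\mu\,(D*_{\tau+c_1\log r,\,z})\,r^{-\mu}=r\,D*_{\tau,\,z/r}\,.
\end{equation}
The equivariant quantum differential equations are
\begin{equation}\label{qde}
\der_Df=-D*_{\tau,z}f,\qquad D\in H^2(X).
\end{equation}
By a solution we mean a family $f(\tau;z)$ holomorphic in $z$ near $0$. Set
\[
\hat f(r;\tau;z)=r^\mu f(\tau+c_1\log r;z).
\]
By \eqref{hom},
\begin{equation}\label{ray}
\der_r\hat f=(\mu/r-c_1*_{\tau,z/r})\hat f,\qquad \der_D\hat f=-r\,D*_{\tau,z/r}\hat f .
\end{equation}
Another choice of basis multiplies $\hat f$ by $1+O(r^{-2})$, which affects none of the limits below.

\subsection{Solutions labeled by $K$-theory}
For small $z$, system \eqref{qde} has a unique fundamental solution $L(\tau)e^{-\tau}$, the Levelt solution, in which $e^{-\tau}$ acts by the equivariant cup product and $L=1+\sum_{\beta\ne0}L_\beta(z)e^{\tau\cdot\beta}$ is a series over effective classes, see \cite{Gi}. The series converges for all $\tau$, because $L(\tau+c_1\log r)$ solves a linear equation in $r$ with polynomial coefficients and a nonresonant regular singularity at $r=0$. We call $A(z)$ the {\it principal term\/} of the solution $Le^{-\tau}A$.

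For a bundle with equivariant Chern roots $\delta_j$, set $\Ch=\sum e^{2\pi\ii\delta_j}$ and $\Gh=\prod\Gamma(1+\delta_j)$. For $E\in K_G(X)$, let $\Psi_E$ be the solution with principal term $(2\pi)^{-d/2}\,\Gh(TX)\Ch(E)$. For a line bundle $\mathcal L$,
\begin{equation}\label{twist}
\Psi_{E\ox\mathcal L}(\tau)=\Psi_E\bigl(\tau-2\pi\ii\,c_1(\mathcal L)\bigr).
\end{equation}

For two solutions, define
\begin{equation}\label{pair}
[f,g]=\bigl(\hat f(e^{\pi\ii}r;\tau;-z),\ \hat g(r;\tau;z)\bigr)_{z/r}\,.
\end{equation}
This expression does not depend on $\tau$ by \eqref{ray}, and then does not depend on $r$ by homogeneity. Let $\chi(E,E')$ be the equivariant Euler form, regarded as a character evaluated at $e^{2\pi\ii z}$.

\begin{lem}[cf.\ \cite{I}]\label{euler}
We have $[\Psi_E,\Psi_{E'}]=\chi(E,E')$.
\end{lem}
\begin{proof}
Let $r\to0$ in \eqref{pair}, so that $L\to1$. The limit is
\[
(2\pi\ii)^{-d}\int_X\Ch(E^*)\Ch(E')\prod_je^{\pi\ii\delta_j}\,\Gamma(1+\delta_j)\Gamma(1-\delta_j),
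\]
where $\delta_j$ are the Chern roots of $TX$. The $j$-th factor equals $2\pi\ii\delta_j/(1-e^{-2\pi\ii\delta_j})$, and the Riemann--Roch formula applies.
\end{proof}

\section{Stokes bases}\label{secS}

\subsection{Idempotents}
Let $M\subset H^2(X)$ be the set where $*_\tau$ is semisimple. Assume that $M$ is nonempty. Locally on $M$ there is an orthonormal basis $\psi_a$, unique up to order and signs, with $\psi_a*\psi_b=\delta_{ab}\Delta_a\psi_a$. Let $\Pi$ be the matrix with columns $\psi_a$, let $c_1*\psi_a=u_a\psi_a$, and let $U=\operatorname{diag}(u_a)$. Define the rotation coefficients by
\begin{equation}\label{rot}
\Lambda_{aa}=0,\qquad\Lambda_{ab}=\Delta_a^{-2}\langle\psi_a,\psi_a,\psi_a,\psi_b\rangle_\tau\,,\quad a\ne b.
\end{equation}
The standard relations of a semisimple Frobenius manifold \cite{D2} are
\begin{equation}\label{frob}
D*\psi_a=(\der_Du_a)\psi_a\,,\qquad\Pi^{-1}d\Pi=[\Lambda,dU],\qquad V:=\Pi^{-1}\mu\Pi=[U,\Lambda].
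\end{equation}
They do not require the $u_a$ to be distinct. For instance, the second relation is obtained by differentiating $\langle\psi_a,\psi_b,\psi_c\rangle=\delta_{ab}\delta_{ac}\Delta_a$ in the first order neighborhood of $M$ in $H^*(X)$. The third follows from it because $\der_{c_1}\Pi=-\mu\Pi$ and $\der_{c_1}U=U$.

Substitute $\hat f=\Pi(1+\Lambda/r)w$. By \eqref{frob}, equations \eqref{ray} become
\begin{gather}
\der_rw=(-U+R)w,\qquad R=(1+\Lambda/r)^{-1}\bigl(r^{-2}(1+V)\Lambda-Z(1+\Lambda/r)\bigr),\label{wr}\\
\der_Dw=\bigl(-r\,\der_DU+O(1/r)\bigr)w,\label{wD}
\end{gather}
where $Z=\Pi^{-1}(c_1*_{\tau,z/r}-c_1*_\tau)\Pi$. By \eqref{hom}, $R=O(r^{-2})$. These estimates are locally uniform in $\tau$ and $z$.

The next lemma, of Levinson's type \cite{CL}, is proved in Appendix \ref{appA}. What matters is that its constants do not depend on $U$.

\begin{lem}\label{lev}
Let $U=\operatorname{diag}(u_a)$ be constant, and let $R(r)$ be holomorphic with $\|R\|\le C|r|^{-2}$ for $|r|\ge r_0$. There are $r_1,C_1$, depending only on $r_0,C$, and solutions $w_a$ of $\der_rw=(-U+R)w$ such that
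\begin{equation}\label{unif}
\|e^{ru_a}w_a-e_a\|\le C_1/\re r\qquad\text{for}\quad\re r\ge r_1,
\end{equation}
where $e_a$ is the standard basis. If no $u_a-u_b$ is a nonzero real number, then $e^{ru_a}w_a\to e_a$ as $r\to\infty$, $\re r\ge0$. If $R$ is holomorphic in a parameter, so is $w_a$, and the convergence is locally uniform.
\end{lem}

\subsection{Definition of Stokes bases}
\begin{defn}
A point $\tau\in M$ is admissible if no $u_a-u_b$ is a nonzero real number. Solutions $f_a$ form a Stokes basis at such a point if
\begin{equation}\label{stokes}
e^{ru_a}\hat f_a(r;\tau;z)\to\psi_a\qquad\text{as}\quad r\to\infty
\end{equation}
along every ray with $|\arg r|<\pi/2$.
\end{defn}

\begin{lem}\label{exist}
At an admissible point the Stokes basis exists, is unique once the $\psi_a$ are chosen, and is entire in $z$. Limit \eqref{stokes} holds for $|\arg r|\le\pi/2$, locally uniformly in $z$. In this sector, for any solution $f=\sum c_bf_b$,
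\begin{equation}\label{coef}
c_b\,e^{-ru_b}=O(\|\hat f\|).
\end{equation}
\end{lem}
\begin{proof}
Apply Lemma \ref{lev} to \eqref{wr}. The matrix with columns $e^{ru_b}\hat f_b$ has an invertible limit, which gives \eqref{coef}. If $e^{ru_a}\hat f$ is bounded on every ray with $|\arg r|<\pi/2$, then $c_b\ne0$ forces $u_b-u_a\in\R_{\ge0}$, hence $u_b=u_a$. The limit of $e^{ru_a}\hat f$ then determines these $c_b$. This proves uniqueness.
\end{proof}

Replacing $\tau$ by $\tau+\ii\ph c_1$ multiplies every $u_a$ by $e^{\ii\ph}$. The Stokes basis at the new point is the basis that satisfies \eqref{stokes} at $\tau$ for $|\arg r-\ph|\le\pi/2$. We call this operation a {\it rotation\/}. The nonadmissible values of $\ph$ form a discrete set.

\begin{lem}\label{const}
The Stokes basis is constant along a smooth path of admissible points on which the set of pairs $a,b$ with $u_a=u_b$ is constant.
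\end{lem}
\begin{proof}
Let $f$ be the $a$-th Stokes solution at a point $\tau_0$ of the path. Let $c_b(\tau)$ be its coordinates in the Stokes basis at a nearby point $\tau$ of the path. By \eqref{ray} and Gronwall's inequality, $e^{ru_a(\tau)}\hat f(r;\tau)=O(e^{\eta|r|})$ for $\re r\ge0$, where $\eta\to0$ as $\tau\to\tau_0$. By \eqref{coef} and admissibility, $c_b=0$ unless $u_b=u_a$.

By \eqref{unif} at one fixed $r$, the $c_b(\tau)$ are locally bounded. Hence $x=e^{ru_a}w$ is bounded as $r\to+\infty$, locally uniformly along the path. For $u_b=u_a$ the coordinate $x_b$ tends to $c_b(\tau)$, and by \eqref{wD} its derivative along the path is $O(1/r)$. So $c_b$ is constant.
\end{proof}

Applied to small rotations, the lemma shows that \eqref{stokes} holds for $|\arg r|\le\pi/2+\delta$ with some $\delta>0$.

Let $f_a'$ be the basis that satisfies \eqref{stokes} for $|\arg r+\pi|\le\pi/2$. The {\it Stokes matrix\/} $(s_{ab})$ is defined by $f_b=\sum_as_{ab}f'_a$.

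\begin{lem}\label{gram}
We have $s_{ab}=[f_a,f_b]$. Moreover, $[f_a,f_a]=1$, and $[f_a,f_b]=0$ if $a\ne b$ and $\im u_a\le\im u_b$.
\end{lem}
\begin{proof}
On the ray $\arg r=-\pi/2$, formula \eqref{pair} gives $[f_a,f_b]=e^{r(u_a-u_b)}(\delta_{ab}+o(1))$. This proves the last two claims. The same expression for $[f_a,f'_b]$ holds in a closed half-plane, so $[f_a,f'_b]=\delta_{ab}$. This proves the first claim.
\end{proof}

\subsection{Mutations}
An ordered basis of solutions is {\it exceptional\/} if its Gram matrix for $[\,,]$ is upper unitriangular. A mutation replaces two neighbors $(f,g)$ by $(g-[f,g]f,\,f)$, or is the inverse operation. Two exceptional bases are {\it equivalent\/} if they are related by mutations and sign changes. Two exceptional orderings of the same basis are equivalent, since they are related by transpositions of orthogonal neighbors. By Lemma \ref{gram}, a Stokes basis ordered by nonincreasing $\im u_a$ is exceptional. We call this the Stokes order.

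\begin{prop}\label{mut}
The Stokes bases at any two admissible points are equivalent.
\end{prop}
\begin{proof}
First let $\tau\in M$ be arbitrary. Let $f_a^\pm$ be the Stokes bases at $\tau\pm\ii\ph c_1$ for small $\ph>0$. By Lemma \ref{const} they do not depend on $\ph$, so both satisfy \eqref{stokes} at $\tau$ on all rays with $|\arg r|<\pi/2$. By \eqref{coef}, $f_a^+-f_a^-$ is a combination of the $f_b^-$ with $u_b-u_a>0$.

Group the indices by the value of $\im u_a$. Each group is consecutive in both Stokes orders. It is ordered by increasing $\re u_a$ for $f^-$, and in the opposite way for $f^+$. Let $N_a$ be the span of the $f_b^-$ that follow $f_a^-$ in its group. It is also spanned by the corresponding $f_b^+$. Thus $f_a^+\in f_a^-+N_a$ and $[f_a^+,N_a]=0$. These two conditions characterize the right mutation of $f_a^-$ through $N_a$. Hence $f^+$ is equivalent to $f^-$, and the Stokes bases at all admissible rotations of $\tau$ lie in one equivalence class.

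Let $M^\circ\subset M$ be the set where the number of distinct $u_a$ is maximal. It is the complement of an analytic subset, hence connected. Admissibility is an open condition on $M^\circ$. By Lemma \ref{const}, the equivalence class is locally constant on $M^\circ$, hence constant.

Finally, let $\tau\in M\setminus M^\circ$ be admissible. On a generic complex line $\tau+v\xi$, each difference $u_a-u_b$ is identically zero, or nonreal at $v=0$, or asymptotic to $cv^k$ with $k>0$. So for generic $\arg v$ and small $|v|>0$ the points $\tau+v\xi$ are admissible and lie in $M^\circ$. They have a common Stokes basis. Estimate \eqref{unif} survives as $v\to0$, so this basis is also the Stokes basis at $\tau$.
\end{proof}

By a full exceptional collection we mean a sequence of objects of $D^b_G(X)$ whose images form a full exceptional collection in $D^b(X)$. By Lemma \ref{euler}, mutations and shifts of objects induce mutations and sign changes of the solutions $\Psi_E$.

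\begin{defn}\label{defG}
Equivariant Gamma conjecture II holds for $X$ with a full exceptional collection $\Ec$ if at some admissible point the Stokes basis is $\{\Psi_E\}_{E\in\Ec}$, up to order and signs.
\end{defn}

\begin{cor}\label{every}
In this case, at every admissible point the Stokes basis in the Stokes order is labeled by a full exceptional collection obtained from $\Ec$ by mutations and shifts. The Stokes matrix is the Gram matrix of that collection. The conjecture also holds with $\Ec\ox\mathcal L$ for any line bundle $\mathcal L$.
\end{cor}
\begin{proof}
Combine Proposition \ref{mut}, Lemmas \ref{euler} and \ref{gram}, and formula \eqref{twist}.
\end{proof}

At $z=0$, the functions $\Ph_E$ are the flat sections of \cite{GGI}, with $1/r$ as the loop parameter. So the corollary gives \cite[Conjecture 4.6.1]{GGI} at every semisimple point of $H^2(X)$ and for every admissible phase. The convergence of the big quantum product assumed there follows from semisimplicity \cite{C}; see also \cite{LLYZ} for $G/P$.

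\section{Grassmannians and quadrics}\label{secF}

\subsection{Statement}
Let $(F,\Hs)$ be either $(\Gr(k,n),GL_n)$ or $(Q^m,GSpin_{m+2})$ with $m\ge3$. In this section $G$ is the derived group of $\Hs$, and $\tau=0$ unless stated otherwise. The connected center $\C^\times$ of $\Hs$ acts trivially on $F$, and acts with weight one on the standard, respectively spin, representation. It acts on an $\Hs$-equivariant exceptional object with some weight $w\in\Z$. Mutations preserve this weight.

The following are full exceptional collections by \cite{K}, and we call them Kapranov collections. On $\Gr(k,n)$, with tautological bundle $\Sc$, take the bundles $\Sigma^\alpha\Sc^*\ox\Oc(c)$, where $c$ is fixed and $\alpha$ runs over the partitions in the $k\times(n-k)$ rectangle. On $Q^m$ take
\begin{equation}\label{kap}
\Oc(c-m+1),\dots,\Oc(-1),\ \Sc_\pm,\ \Oc,\dots,\Oc(c),\qquad0\le c<m.
\end{equation}
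Here $\Sc_\pm$ are the spinor bundles, which are mutually orthogonal for even $m$ and are one and the same bundle for odd $m$. The bundle $\Sc_\pm$ is a subbundle of a trivial bundle with quotient $\Sc_\mp(1)$.

For a principal $\Hs$-bundle, let $\theta=c_1/\operatorname{rank}$ of the bundle associated with the standard, respectively spin, representation. Over $\PP^1$ the number $\theta$ determines the topological type, and it runs over $\frac1n\Z$, respectively $\frac12\Z$. Let $Y\to\PP^1$ be the associated $F$-bundle. The {\it Seidel element\/} $S_\theta\in H^*(F)$ is the sum, over all section classes of $Y$, of the virtual cycles of stable sections evaluated in one fiber. We use two of its properties, see \cite{Se,LMP} and \cite[Section 11.4]{MS}. First, $S_{\theta+\theta'}=S_\theta*S_{\theta'}$. Second, the count of stable sections with classes $x_1,x_2,x_3$ inserted in three distinct fibers, summed over section classes, is $(x_1*x_2*S_\theta,\,x_3)$.

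\begin{prop}\label{fiber}
There are an $\Hs$-equivariant full exceptional collection $(E_i)$ on $F$, with weights $w_i$, and a bounded open interval $J$ with the following properties.

{\rm(i)} The collection is obtained from a Kapranov collection by mutations and shifts. If $F$ is a projective space or a quadric, it contains a line bundle.

{\rm(ii)} For $\ph\in J$ the point $\ii\ph c_1$ is admissible, and the $\Psi_{E_i}$ form the Stokes basis there. That is, the normalized idempotents can be numbered so that
\begin{equation}\label{fib}
e^{ru_i}\,\Ph_{E_i}(r;0;z)\to\psi_i\,,\qquad|\arg r-\ph|\le\pi/2 .
\end{equation}

{\rm(iii)} We have $S_\theta*\psi_i=e^{-2\pi\ii w_i\theta}\,\psi_i$.
\end{prop}

\subsection{Projective spaces and quadrics}\label{secPQ}
Let $F=\PP^{m-1}$ or $Q^m$, so that $c_1=mh$ for the hyperplane class $h$. Set $\eta=e^{2\pi\ii/m}$. The quantum cohomology is semisimple, and $c_1*$ has the simple eigenvalues $u_j=u_0\eta^{-j}$, $j\in\Z/m$, where $u_0>0$. For a quadric there is also the eigenvalue $0$. Its eigenspace is spanned by $[\mathrm{pt}]-1$ and, for even $m$, the primitive class $e$; see for example \cite{HK}. By \eqref{twist},
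\begin{equation}\label{tw}
\Ph_{E(1)}(r)=\eta^\mu\,\Ph_E(r/\eta).
\end{equation}

\begin{lem}\label{line}
With suitable signs of $\psi_j$, we have $e^{ru_j}\Ph_{\Oc(j)}\to\psi_j$ on every ray with $|\arg r-2\pi j/m|<\pi$.
\end{lem}
\begin{proof}
By \eqref{tw} we may take $j=0$. Let $z_a$ be the weights of $H^0(\Oc(1))$, so that $\sum z_a=0$, and let $q=r^m$. Givental's formula for the equivariant $J$-function \cite{Gi} identifies $(2\pi)^{d/2}(\Psi_\Oc(c_1\log r),1)_z$ with the sum of residues of
\[
q^{-t}\prod_a\Gamma(t-z_a)\quad\text{for}\ \PP^{m-1},\qquad\quad
q^{-t}\,\Gamma(2t)^{-1}\prod_a\Gamma(t-z_a)\quad\text{for}\ Q^m .
\]
These sums are constant multiples of the Meijer functions $G^{m,0}_{0,m}(q)$ and $G^{m+2,0}_{2,m+2}(4q)$. By Barnes' expansion \cite[Section 5.7]{Lu}, they are asymptotic to $Cr^{-d/2}e^{-u_0r}$ in a sector around the positive axis. Here $C\ne0$ does not depend on $z$.

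For generic $z$ the class $h$ separates the torus fixed points, so it generates the equivariant cohomology. Hence all coordinates of $\Psi_\Oc$ are obtained from $(\Psi_\Oc,1)_z$ by differential operators with coefficients rational in $q$. Thus $\Ph_\Oc=O(r^Ne^{-u_0r})$ on the positive axis for some $N$.

Take the Stokes basis for any admissible half-plane that contains the positive axis. By \eqref{coef}, $\Psi_\Oc=c(z)f_0$. The leading term found above shows that $c$ is constant, and $[\Psi_\Oc,\Psi_\Oc]=1$ gives $c=\pm1$. These half-planes cover all rays with $|\arg r|<\pi$.
\end{proof}

Let $J$ be a short generic interval near $-\pi/m$, let $\ph\in J$, and let $(f_a)$ be the Stokes basis at $\ii\ph c_1$. Define $c$ by the condition that $\ph<2\pi j/m<\ph+\pi$ exactly for $j=0,\dots,c$. Then $\ph-\pi<2\pi j/m<\ph$ exactly for $j=c-m+1,\dots,-1$. In the Stokes order this second group of indices comes first, then the eigenvalue $0$ if present, and then the first group.

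Let $0\le j\le c$. On the ray $\arg r=\ph+\pi/2$, the solution $f_j$ decays at the rate $u_0\sin(2\pi j/m-\ph)$. The solutions that decay faster are those that follow $f_j$ in the Stokes order. Their indices form an interval in $[0,c]$ adjacent to $j$, possibly empty. Let $N_j$ be their span. By Lemma \ref{line}, formula \eqref{coef}, and Lemma \ref{gram},
\[
f_j\in\Psi_{\Oc(j)}+N_j\,,\qquad[N_j,f_j]=0 .
\]
By induction, $N_j$ is spanned by the $\Psi_{\Oc(j')}$ with $j'$ in that interval. Hence $f_j$ is labeled by $\Oc(j)$ if the interval lies to the right of $j$. Otherwise it is labeled by the left mutation of $\Oc(j)$ through the interval. So $f_0,\dots,f_c$ are labeled by a mutation of $\Oc,\dots,\Oc(c)$, and the last of them in the Stokes order is labeled by a line bundle.

The same argument on the ray $\arg r=\ph-\pi/2$ shows that the second group is labeled by a mutation of $\Oc(c-m+1),\dots,\Oc(-1)$. This proves (i) and (ii) for $\PP^{m-1}$.

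For a quadric, compare the orthogonality relations of Lemma \ref{gram} with those of \eqref{kap}. They show that $\Psi_{\Sc_\pm}$ lie in the span of the Stokes solutions with eigenvalue $0$. So $\Ph_{\Sc_\pm}$ have limits $y_\pm(z)\in\ker(h*)$ in our half-plane, which contains the rays $\arg r=0$ and $\arg r=-2\pi/m$. The sum $\Ph_{\Sc_\pm}+\Ph_{\Sc_\mp(1)}$ is a multiple of $\Ph_\Oc$, so it tends to zero on the positive axis. By \eqref{tw}, $y_\pm+\eta^\mu y_\mp=0$. The operator $\eta^\mu$ negates $[\mathrm{pt}]-1$ and fixes $e$. Therefore
\[
y_++y_-=a(z)([\mathrm{pt}]-1),\qquad y_+-y_-=b(z)\,e,
\]
where the second formula concerns even $m$ only.

For even $m$, a reflection in $O(m+2)$ exchanges $\Sc_\pm$ and negates $e$. So in both cases $a$ and $b$ are invariant under the Weyl group of $O(m+2)$, which contains $-1$. Thus $a$ and $b$ are even. By \eqref{pair} and Lemma \ref{euler}, $a(z)a(-z)$ and $b(z)b(-z)$ are constant. So $y_\pm$ are constant unit vectors, orthogonal for even $m$. For odd $m$ this vector is the normalized idempotent in $\ker(h*)$. For even $m$ the reflection exchanges the two normalized idempotents in $\ker(h*)$, suitably signed. Their sum and difference are therefore proportional to $[\mathrm{pt}]-1$ and $e$, and they coincide with $y_\pm$ up to order and signs. This proves (i) and (ii) for quadrics.

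\subsection{Grassmannians}\label{secGr}
Let $x_1,\dots,x_k$ be the Chern roots of $\Sc^*$. We use the quantum Satake correspondence, see \cite[Section 6]{GGI} and, for the equivariant case, \cite{CV2}. Multiplication by $\prod_{a<b}(x_a-x_b)$ identifies $H^*_G(\Gr(k,n))$ with $\bigwedge^kH^*_G(\PP^{n-1})$ and respects $\mu$. Quantum multiplication by $c_1(\Sc^*)$ at the parameter $q$ becomes $\sum_ax_a*$ at the parameter $(-1)^{k-1}q$. At $z=0$ the quantum cohomology acts by the symmetric polynomials in the operators $x_a*$, and $c_k(\Sc^*)$ acts by their product.

So a wedge product of solutions for $\PP^{n-1}$, evaluated at $\log q+\pi\ii(k-1)$, is a solution for $\Gr(k,n)$. We have
\[
\Gh(T\Gr)=\prod_{a,l}\Gamma(1+x_a-z_l)\,\prod_{a<b}\frac{\sin\pi(x_a-x_b)}{\pi(x_a-x_b)}\,.
\]
Comparing principal terms by means of Weyl's character formula gives
\begin{equation}\label{wedge}
\Psi_{\Oc(j_1)}\wedge\dots\wedge\Psi_{\Oc(j_k)}=\ii^{k(k-1)/2}\,\Psi_{\Sigma^\alpha\Sc^*},\qquad\alpha_a=j_a-k+a .
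\end{equation}
The corresponding isomorphism $\bigwedge^kK_\Hs(\PP^{n-1})\to K_\Hs(\Gr(k,n))$ raises the weight by $k(k-1)/2$. It is an isometry. Indeed, for $\alpha,\alpha'$ in the rectangle, $\chi(\Sigma^\alpha\Sc^*,\Sigma^{\alpha'}\Sc^*)$ is the skew Schur function $s_{\alpha'/\alpha}$ by \cite{K}, and the Jacobi--Trudi formula expresses it as the required minor.

Let $e_1,\dots,e_n$ be an exceptional basis of $K_\Hs(\PP^{n-1})$. Then $\chi(e_I,e_{I'})=0$ unless $I\le I'$ componentwise. Given $a$, refine this partial order to a linear order in which $I\cup\{a\}$ and $I\cup\{a+1\}$ are always adjacent. The Euler form on each such pair equals $\chi(e_a,e_{a+1})$. So a mutation of $(e_a,e_{a+1})$ induces mutations of these pairs and sign changes of some other $e_I$. Hence the wedge products of the classes found in Section \ref{secPQ} are the classes of a collection obtained from a Kapranov collection by mutations and shifts.

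The corresponding solutions have exponential asymptotics in the half-plane of Section \ref{secPQ} rotated by $-\pi(k-1)/n$. Their leading coefficients do not depend on $z$. They are wedge products of idempotents, hence multiples of idempotents of $\Gr(k,n)$. They have norm one by \eqref{pair} and Lemma \ref{euler}. Shrinking the interval $J$ if necessary, we obtain (i) and (ii).

\subsection{Seidel elements}
It suffices to check (iii) for one generator $\theta$. A section class with vertical Chern number $-l$ contributes to $S_\theta$ in degree $l$.

For the Grassmannian take the bundle $\Oc^{n-1}\oplus\Oc(-1)$, with $\theta=-1/n$. Here $l=k+n\deg\Sc$ and $\deg\Sc\le0$, so only $\deg\Sc=0$ contributes. These sections are unobstructed and sweep out $\Gr(k,n-1)$. Thus $S_\theta=c_k(\Sc^*)$. On the idempotent with indices $j_1,\dots,j_k$, the operators $x_a*$ have the eigenvalues $e^{\pi\ii(k-1-2j_a)/n}$. Their product is $e^{2\pi\ii w/n}$, where $w=k(k-1)/2-\sum j_a$ is the weight of the corresponding object. This is (iii).

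For the quadric take the orthogonal bundle $\Oc(1)\oplus\Oc^m\oplus\Oc(-1)$, with $\theta=1/2$. Here $l$ is $m$ times the degree of the isotropic line subbundle. Degree one gives the single unobstructed section $\Oc(1)$. All stable sections of degree zero lie in the hyperplane $\Oc(1)\oplus\Oc^m$, so they miss a general point and contribute nothing. Thus $S_\theta=[\mathrm{pt}]$. Since $[\mathrm{pt}]=h^{*m}/2-1$ and $h^{*(m+1)}=4h$, it acts by $1$ on the $\psi_j$ and by $-1$ on $\ker(h*)$. The corresponding objects have even and odd weights, respectively. Proposition \ref{fiber} is proved.

\section{Stokes bases for a fibration}\label{secP}

\subsection{Product formula}
Let $G$ be arbitrary again. Let $P\to B$ be a $G$-equivariant principal $\Hs$-bundle, and let $\pi:X=P\times_\Hs F\to B$. Assume that $X$ and $B$ are Fano and that the small quantum cohomology of $B$ is generically semisimple. Let $T^v$ be the vertical tangent bundle, $c_v=c_1(T^v)$, and $c_B=c_1(B)$. We have the class $\theta\in H^2(B;\mathbb Q)$. The symbols $E_i,w_i,u_i,\psi_i,J$ refer to Proposition \ref{fiber}, and $\Ec_i$ is the object on $X$ associated with $E_i$.

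Set $A_i=(2\pi)^{-d_F/2}\,\Gh(T^v)\Ch(\Ec_i)$. For a solution $g$ on $B$ with principal term $A$, let $\Ec_i\boxtimes g$ be the solution on $X$ with principal term $A_i\,\pi^*A$. In particular,
\[
\Ec_i\boxtimes\Psi_E=\Psi_{\Ec_i\ox\pi^*E}\,.
\]

Choose $\tau_B\in H^2(B)$ so that all the points
\[
\tau_i=\tau_B-2\pi\ii\,w_i\theta
\]
are semisimple. Let $\phi_{ij}$ be the normalized idempotents at $\tau_i$, and $v_{ij}$ the eigenvalues of $c_B*_{\tau_i}$. After a rotation of $\tau_B$ we may assume that no difference $v_{ij}-v_{i'j'}$ is a nonzero real number. Let $(g_{ij})_j$ be the Stokes basis for $B$ at $\tau_i$.

\begin{thm}\label{product}
For all but finitely many $\ph\in J$ and all sufficiently small $\ep$ with $\arg\ep=-\ph$, the point $\tau_\ep=\pi^*\tau_B-c_v\log\ep$ is admissible for $X$. The Stokes basis at this point consists of the solutions $\Ec_i\boxtimes g_{ij}$.
\end{thm}

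The theorem is proved in Section \ref{secproof}. We study solutions on the surface
\[
\tau(s,t)=\pi^*\tau_B+c_v\log s+c_B\log t
\]
in two limits: $t\to\infty$ with $\ep=t/s$ fixed, and $s\to\infty$ with $t$ fixed.

\subsection{Limit of the quantum product}\label{secprod}
The equivariant cohomology of $F$ for $\Hs/\C^\times$ is the same as for the derived group of $\Hs$, and it maps to $H^*_G(X)$. Products of basis elements for $F$ and for $B$ form a basis for $X$. Thus $H^*(X)=H^*(F)\ox H^*(B)$, with $\mu=\mu_F+\mu_B$ and $c_v=c_1(F)\ox1$.

\begin{lem}\label{GW}
Let $k\ge3$, let $x_l\ox b_l$ be basis elements, and let $\beta_B=\pi_*\beta$. Set
\[
\nu=\sum_l\deg x_l-d_F-c_v\cdot\beta .
\]
The equivariant invariant $\langle x_1\ox b_1,\dots,x_k\ox b_k\rangle_\beta$ vanishes if $\nu<0$. If $\nu=0$ and $k=3$, it equals
\[
(x_1*x_2*S_{\theta\cdot\beta_B},\,x_3)\ \langle b_1,b_2,b_3\rangle_{\beta_B}\,,
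\]
where the first factor is computed in the nonequivariant quantum cohomology of $F$ at $\tau=0$.
\end{lem}

The lemma is proved in Appendix \ref{appB}. Set $\Theta=s^{\mu_F}t^{\mu_B}$ and $\rho=(s^{d_F}t^{d_B})^{1/2}$.

\begin{lem}\label{scale}
There are $k$-linear forms $C_k(\ep,\zeta)$, polynomial in $\ep$ and $\zeta$, such that
\begin{equation}\label{Ck}
\langle\Theta^{-1}a_1,\dots,\Theta^{-1}a_k\rangle_{\tau(s,t),z}=\rho^{k-2}\,t^{3-k}\,C_k(t/s,\,z/t)(a_1,\dots,a_k).
\end{equation}
The form $C_3$ defines a product $\circ_{\ep,\zeta}$, polynomial in $\ep,\zeta$, with the invariant pairing $C_3(\cdot,\cdot,1)$, and
\begin{equation}\label{conj}
\Theta\,(c_v*)\,\Theta^{-1}=s\,c_v\circ_{t/s,\,z/t}\,,\qquad\Theta\,(c_B*)\,\Theta^{-1}=t\,c_B\circ_{t/s,\,z/t}\,.
\end{equation}
At $\ep=0$ the pairing is the product pairing, and
\begin{equation}\label{lim}
(\psi_i\ox b)\circ_{0,\zeta}(\psi_{i'}\ox b')=(\psi_i*\psi_{i'})\ox(b*_{\tau_i,\zeta}b').
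\end{equation}
\end{lem}
\begin{proof}
Let $a_l=x_l\ox b_l$. The invariant of class $\beta$ is a homogeneous polynomial in $z$ of degree
\[
N=\nu+\sum_l\deg b_l-d_B-c_B\cdot\beta_B-(k-3).
\]
It enters the left-hand side of \eqref{Ck} with the factor $e^{\tau_B\cdot\beta_B}\rho^{k-2}t^{3-k}(t/s)^\nu t^{-N}$. By Lemma \ref{GW} only $\nu\ge0$ occurs, which proves \eqref{Ck}.

Since $\Theta^{-1}1=\rho$, the form $C_3(\cdot,\cdot,1)$ is the Poincar\'e pairing transported by $\Theta$. Its determinant is a nonzero constant, so $\circ$ is polynomial. We have $\Theta(\Theta^{-1}a*\Theta^{-1}b)=\rho\;a\circ b$. Together with $\Theta^{-1}c_v=\rho c_v/s$ and $\Theta^{-1}c_B=\rho c_B/t$, this gives \eqref{conj}.

At $\ep=0$ only the terms with $\nu=0$ remain, and $\beta$ is determined by $\beta_B$ and $\nu$. Apply Lemma \ref{GW}. By Proposition \ref{fiber}(iii), $e^{\tau_B\cdot\beta_B}S_{\theta\cdot\beta_B}$ acts on $\psi_i$ as $e^{\tau_i\cdot\beta_B}$. This gives \eqref{lim} and the claim on the pairing.
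\end{proof}

For a solution $f$ on $X$, set
\[
Y_f(s,t)=\Theta\,f(\tau(s,t)).
\]
By \eqref{lim}, the product $\circ_{\ep,0}$ is semisimple for small $\ep$. Its normalized idempotents $\tilde\psi_{ij}(\ep)$ are holomorphic at $\ep=0$, with $\tilde\psi_{ij}(0)=\psi_i\ox\phi_{ij}$. In particular, $\tau_\ep=\tau(1/\ep,1)$ is a semisimple point. Let $u_{ij}(\ep)$ be the eigenvalues of $c_1*$ there.

\begin{lem}\label{first}
We have $u_{ij}(\ep)=u_i/\ep+v_{ij}+O(\ep)$. For all but finitely many $\ph\in J$, the points $\tau_\ep$ with $\arg\ep=-\ph$ and $|\ep|$ small are admissible and have a common Stokes basis $f_{ij}$. For some $r_1$,
\begin{equation}\label{key}
Y_{f_{ij}}(t/\ep,t)=e^{-t\,u_{ij}(\ep)}\bigl(\tilde\psi_{ij}(\ep)+O(1/\re t)\bigr),\qquad\re t\ge r_1,
\end{equation}
uniformly in these $\ep$.
\end{lem}
\begin{proof}
By \eqref{conj}, $u_{ij}$ is an eigenvalue of $(c_v/\ep+c_B)\circ_{\ep,0}$. So it is meromorphic at $\ep=0$ with polar part $u_i/\ep$. The corresponding eigenvalue at $\tau(s,t)$ is $t\,u_{ij}(t/s)$. Applying $t\der_t=\der_{c_B}$ and using \eqref{frob}, we see that $u_{ij}+\ep u_{ij}'$ is the eigenvalue of $c_B\circ_{\ep,0}$. Hence the constant term of $u_{ij}$ is $v_{ij}$.

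Each difference of eigenvalues is identically zero or asymptotic to $c\ep^k$ with $c\ne0$. If $k=0$, then $c$ is nonreal by the choice of $\tau_B$. If $k\ne0$, then $c\ep^k$ is nonreal for all but finitely many $\ph\in J$. This gives admissibility, and Lemma \ref{const} gives the common Stokes basis.

Consider equation \eqref{wr} at $\tau_\ep$, with $r=t$. Let $\tilde\Pi(\ep)$ be the matrix with columns $\tilde\psi_{ij}$. Then $\Pi=\ep^{\mu_F}\tilde\Pi$ and $Y_f(t/\ep,t)=\tilde\Pi(1+\Lambda/t)w$. The matrix $V=\tilde\Pi^{-1}\mu\tilde\Pi$ is bounded as $\ep\to0$. So is $\Lambda$: by \eqref{Ck} for $k=3,4$, the powers of $\rho$ cancel in \eqref{rot}. Finally,
\[
\tilde\Pi Z\tilde\Pi^{-1}=\ep^{-1}\bigl(c_v\circ_{\ep,z/t}-\,c_v\circ_{\ep,0}\bigr)+\bigl(c_B\circ_{\ep,z/t}-\,c_B\circ_{\ep,0}\bigr).
\]
By \eqref{lim}, the operator $c_v\circ_{0,\zeta}$ does not depend on $\zeta$, so the right-hand side is polynomial in $\ep$. It has no terms of degree less than two in $z/t$. Thus $\|R\|\le C|t|^{-2}$ for $|t|\ge r_0$, with $C,r_0$ independent of $\ep$. Now \eqref{key} follows from \eqref{unif}.
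\end{proof}

\subsection{Limit of solutions}
\begin{lem}\label{second}
Let $g$ be a solution on $B$, let $\ph\in J$, and fix $t$ and a small $z$. As $s\to\infty$ in the sector $|\arg s-\ph|\le\pi/2$,
\[
e^{su_i}\,Y_{\Ec_i\boxtimes g}(s,t)\to\psi_i\ox\hat g(t;\tau_i).
\]
\end{lem}
\begin{proof}
Write $L(s,t)=L(\tau(s,t))$. Since $B$ is Fano, $L(s,t)$ is entire in $t$, and $L(s,0)$ involves only curve classes contracted by $\pi$. The invariants of these classes are the equivariant invariants of $F$, with the invariant polynomials in the equivariant parameters of $F$ replaced by the characteristic classes of $P$. Hence $L(s,0)$ is $H_G^*(B)$-linear and is obtained from $L_F(c_1(F)\log s)$ by the same substitution.

This substitution is defined for all Weyl invariant holomorphic germs, and it is continuous. Indeed, such a germ is a holomorphic function of the basic invariants, and for small $z$ the characteristic classes act by commuting operators with spectrum near zero. It sends $\Ch(E_i)$ to $\Ch(\Ec_i)\,e^{-2\pi\ii w_i\theta}$. So the limit \eqref{fib}, which is locally uniform in the equivariant parameters, gives
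\begin{equation}\label{vert}
e^{su_i}\,s^{\mu_F}L(s,0)\,s^{-c_v}A_i\to\psi_i\ox e^{2\pi\ii w_i\theta}.
\end{equation}

Set $K(s,t)=s^{\mu_F}L(s,t)L(s,0)^{-1}s^{-\mu_F}$. The operator $c_B\cup$ commutes with $L(s,0)$ and with $\mu_F$. Therefore
\begin{equation}\label{K}
t\der_tK=-\mathcal AK+K\,(c_B\cup),\qquad K(s,0)=1,
\end{equation}
where
\[
\mathcal A=s^{\mu_F}(c_B*_{\tau(s,t),z})\,s^{-\mu_F}=t^{1-\mu_B}(c_B\circ_{t/s,\,z/t})\,t^{\mu_B}.
\]
The first expression shows that $\mathcal A$ is polynomial in $t$ and equals $c_B\cup$ at $t=0$. The second shows that it is polynomial in $1/s$. For small $z$, equation \eqref{K} is nonresonant at $t=0$. So $K$ is its unique solution holomorphic in $t$, and $K$ is holomorphic in the parameter $1/s$ at $0$.

By \eqref{lim} and \eqref{hom}, at $s=\infty$ the operator $\mathcal A$ acts on $\psi_i\ox H^*(B)$ as $c_B*_{\tau_i+c_B\log t,\,z}$. By uniqueness, $K(\infty,t)$ acts on this subspace as $L_B(\tau_i+c_B\log t)$.

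If $A$ is the principal term of $g$, then
\[
Y_{\Ec_i\boxtimes g}=t^{\mu_B}K(s,t)\Bigl(\bigl(s^{\mu_F}L(s,0)\,s^{-c_v}A_i\bigr)\cdot t^{-c_B}e^{-\tau_B}A\Bigr).
\]
Since $e^{2\pi\ii w_i\theta}e^{-\tau_B}=e^{-\tau_i}$, the lemma follows from \eqref{vert}.
\end{proof}

\subsection{Proof of Theorem \ref{product}}\label{secproof}
Fix a small $z$. The limits in Lemma \ref{second} for the solutions $\Ec_{i'}\boxtimes g_{i'j'}$ are linearly independent, so these solutions form a basis. Write
\[
f_{ij}=\sum_{i',j'}c_{i'j'}\;\Ec_{i'}\boxtimes g_{i'j'}\,.
\]
Fix $t$ with $\re t\ge r_1$, put $s=t/\ep$, and let $\ep\to0$ along the ray $\arg\ep=-\ph$. By Lemma \ref{first}, $e^{su_i}Y_{f_{ij}}$ stays bounded. By Lemma \ref{second}, every product $c_{i'j'}\,e^{s(u_i-u_{i'})}$ then stays bounded. As $t$ varies, $\arg s$ takes all values with $|\arg s-\ph|<\pi/2$. Since $\ii\ph c_1(F)$ is admissible, $c_{i'j'}=0$ unless $u_{i'}=u_i$.

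We can now pass to the limit $\ep\to0$ in \eqref{key}:
\[
\sum_{i',j'}c_{i'j'}\;\psi_{i'}\ox\hat g_{i'j'}(t;\tau_{i'})=e^{-tv_{ij}}\bigl(\psi_i\ox\phi_{ij}+O(1/\re t)\bigr),\qquad\re t\ge r_1 .
\]
Let $t\to\infty$ along the rays with $|\arg t|<\pi/2$. The terms on the left behave as $c_{i'j'}\,e^{-tv_{i'j'}}\psi_{i'}\ox\phi_{i'j'}$, and no $v_{i'j'}-v_{ij}$ is a nonzero real number. The uniqueness argument of Lemma \ref{exist} gives $c_{i'j'}=\delta_{ii'}\delta_{jj'}$. \qed

\medskip
The following corollary is the precise form of Theorem \ref{th2}.

\begin{cor}\label{up}
Let equivariant Gamma conjecture II hold for $B$ with a collection $(E'_j)$. Then it holds for $X$ with the lexicographically ordered collection $(\mathcal K_i\ox\pi^*E'_j)$, where $(\mathcal K_i)$ is the relative form of the Kapranov collection in Proposition \ref{fiber}.
\end{cor}
\begin{proof}
By \cite{K} and \cite[Theorem 3.1]{Sa}, the subcategories $\mathcal K_i\ox\pi^*D^b(B)$ form a semiorthogonal decomposition of $D^b(X)$. So the stated collection is full and exceptional. An $\Hs$-equivariant mutation on the fiber induces a mutation of these subcategories. Hence $(\Ec_i\ox\pi^*E'_j)$ is obtained from the stated collection by mutations and shifts.

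By Corollary \ref{every}, $g_{ij}=\Psi_{E'_{ij}}$, where for each $i$ the collection $(E'_{ij})_j$ is obtained from $(E'_j)$ by mutations and shifts. Perform these operations inside the $i$-th subcategory. The resulting collection $(\Ec_i\ox\pi^*E'_{ij})$ labels the Stokes basis at $\tau_\ep$ by Theorem \ref{product}. By Proposition \ref{mut} the Stokes basis at $\tau_\ep$ is thus equivalent to the basis labeled by the stated collection. Here, and in Corollary \ref{every}, a collection in Definition \ref{defG} is understood up to mutations and shifts.
\end{proof}

\section{Equations for flag varieties}\label{secFl}

\subsection{Partial flag varieties}\label{secA}
Let $\Fla$ parametrize the flags $0=F_0\subset F_1\subset\dots\subset F_N=\C^n$ with $\dim F_i/F_{i-1}=\lambda_i>0$, and let $G=SL_n$. Kapranov's collection on $\Fla$ consists of the bundles
\begin{equation}\label{kapfl}
\Sigma^{\alpha_1}F_1^*\ox\dots\ox\Sigma^{\alpha_{N-1}}F_{N-1}^*\,,
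\end{equation}
where $\alpha_i$ fits in the $\dim F_i\times\lambda_{i+1}$ rectangle.

To compare with \cite{TV2}, read the variables $\gamma_{i,j}$ and $z_a$ there as the Chern roots of the dual bundles $(F_i/F_{i-1})^*$ and $(\C^n)^*$. Set $\kappa=1$ and $\tau=-\sum_i\log p_i\sum_j\gamma_{i,j}$. Then the quantum parameters are $p_{i+1}/p_i$, and the equivariant quantum differential equations of \cite{TV2} become \eqref{qde}.

In \cite[Section 5.4, Theorem 6.17]{TV2}, a class $E\in K_G(\Fla)$ is assigned a hypergeometric solution, a sum of residues of a product of Gamma functions. It is entire in $z$ and also satisfies the qKZ difference equations. By \cite[Proposition 6.23]{TV2}, its principal term is $\Gh(T\Fla)\Ch(E)$. So it equals $(2\pi)^{d/2}\Psi_E$.

\begin{proof}[Proof of Theorem \ref{th1}]
Let $X_i$ be the variety of flags $F_i\subset\dots\subset F_N$. Then $X_{N-1}$ is a Grassmannian, $X_1=\Fla$, and $X_i\to X_{i+1}$ is the Grassmann bundle of $F_{i+1}$. All $X_i$ are Fano. By Proposition \ref{fiber}, Theorem \ref{product}, and Corollary \ref{up}, the variety $\Fla$ has an admissible point, and equivariant Gamma conjecture II holds with a twist of \eqref{kapfl} by a line bundle. The semisimple points are therefore dense, and so are the admissible points, by rotation.

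Corollary \ref{every} removes the twist and gives the collection $(E_a)$ and the Stokes matrix at every admissible point. The equality $f_a=\Psi_{E_a}$ extends from small $z$ to all $z$ because both sides are entire. The sector $|\arg r|\le\pi/2+\delta$ is provided by Lemma \ref{const}.
\end{proof}

In particular, the Stokes solutions for $\Fla$ satisfy the qKZ equations of \cite{TV2}.

\subsection{Other types}
\begin{proof}[Proof of Theorem \ref{th3}]
(i) Build a complete isotropic flag one step at a time, choosing an isotropic line in $F_j^\perp/F_j$. In the symplectic case each step has a projective space as its fiber. In the orthogonal case the fiber is a quadric. We regard a conic as $\PP^1$, and a quadric surface as two successive steps with fiber $\PP^1$. The complete flag variety of $G_2$ is a $\PP^1$-bundle over $Q^5$.

Each step is homogeneous, and a Levi subgroup acts on the fiber through $PGL_n$ or $SO_{m+2}$. The derived group of this Levi subgroup is simply connected, so its central extensions by $\C^\times$ split. Hence the action lifts to $GL_n$ or $GSpin_{m+2}$. Proposition \ref{fiber} and Corollary \ref{up} now apply.

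(ii) The complete flag variety is a tower over $G/P$ of bundles of the same kind, with projective spaces and quadrics as fibers. By Theorem \ref{product}, all varieties in this tower have semisimple points. Say that a variety is {\it integral\/} if its Stokes solutions have the form $\Psi_E$ with $E\in K_G$. By Proposition \ref{mut} it suffices to check this at one admissible point. The top of the tower is integral by (i) and Theorem \ref{th1}.

Let $\pi:X\to B$ be one step, with $X$ integral. Choose $i$ such that $\Ec_i$ is a line bundle. By Theorem \ref{product}, $\Ec_i\boxtimes g_{ij}=\Psi_E$ for some $E\in K_G(X)$. Then $\Ch(E\ox\Ec_i^{-1})$ is pulled back from $B$. Since $\pi_*\Oc=\Oc$, the Grothendieck--Riemann--Roch formula shows that $g_{ij}$ is labeled by $\pi_*(E\ox\Ec_i^{-1})$. So $B$ is integral, and by induction so is $G/P$.

Let $E_a$ label a Stokes basis of $G/P$. By Lemmas \ref{euler} and \ref{gram}, their Gram matrix is unitriangular and equals the Stokes matrix. Therefore any $\Psi_E$ is a combination of the $\Psi_{E_a}$ with coefficients in the representation ring of $G$. The map $E\mapsto\Psi_E$ is injective on $K_G(G/P)$, so the $E_a$ form a basis.
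\end{proof}

\appendix

\section{Proof of Lemma \ref{lev}}\label{appA}

We use the maximum norm on vectors and the corresponding operator norm. Put $x=e^{ru_a}w$. It suffices to solve the integral equations
\[
x_b(r)=\delta_{ab}-\int_r^{r\pm\ii\infty}e^{(u_a-u_b)(r-v)}\,(Rx)_b(v)\,dv .
\]
Each path is vertical, and the sign is chosen for each $b$ so that the exponential has modulus at most one. For a bounded holomorphic function $x$ on the half-plane $\re r\ge r_1$, the integral is at most $\pi C\sup\|x\|/\re r$. Take $r_1=\max(r_0,2\pi C)$. Then the equations have a unique bounded solution, given by a uniformly convergent Neumann series, and $\sup\|x\|\le2$. This gives \eqref{unif} with $C_1=2\pi C$, and holomorphic dependence on parameters.

For the second claim it remains to let $|\im r|\to\infty$ with $\re r$ bounded. First let $\re r\ge r_1$. If $u_b\ne u_a$, the exponential decays along the path, and the integral tends to zero by dominated convergence. If $u_b=u_a$, the two choices of sign give the same integral by Cauchy's theorem, and we choose the path leading away from the real axis. For $0\le\re r\le r_1$, apply Gronwall's inequality on horizontal segments to
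\[
\der_r(x-e_a)=(u_a-U+R)(x-e_a)+Re_a\,.
\]
All these estimates are locally uniform in parameters. \qed

\section{Proof of Lemma \ref{GW}}\label{appB}

Let $p:\Mc_X\to\Mc_B$ be the natural morphism between the spaces of $k$-pointed stable maps of classes $\beta$ and $\beta_B$. Its fiber over $\sigma:C\to B$ is the space of stable sections of $\sigma^*X\to C$ of the given class, with marked points lying over those of $C$. Its virtual dimension is $d_F+c_v\cdot\beta$. The classes $\operatorname{ev}_l^*b_l$ are pulled back from $\Mc_B$. By the projection formula it suffices to show that
\begin{equation}\label{push}
p_*\Bigl(\prod_l\operatorname{ev}_l^*x_l\cap[\Mc_X]^{\rm vir}\Bigr)
\end{equation}
vanishes for $\nu<0$, and equals $(x_1*x_2*S_{\theta\cdot\beta_B},x_3)\,[\Mc_B]^{\rm vir}$ for $\nu=0$, $k=3$. Equivariant classes are defined through finite-dimensional approximations of the Borel construction, and the arguments below apply to these approximations without change.

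Suppose first that $X$ and $B$ are homogeneous, which is the only case used in Theorems \ref{th1} and \ref{th3}. Both stacks are then smooth of the expected dimension, and the general point of $\Mc_B$ has a smooth source curve. So \eqref{push} is a cohomology class of degree $\nu$, and it vanishes for $\nu<0$. For $\nu=0$ it is the integral over the general fiber of $p$, which is smooth of the expected dimension. This integral is the count of sections recalled in Section \ref{secF}. The other section classes contribute nothing to that count, for dimension reasons.

In general we use virtual pullbacks \cite{Ma}, in the spirit of \cite{Be}. Factor $p$ as
\[
\Mc_X\xrightarrow{\ p_1\ }\mathfrak M_B\xrightarrow{\ p_2\ }\Mc_B\,,
\]
where $\mathfrak M_B$ is the stack of prestable maps to $B$ and $p_2$ is stabilization. The spaces of stable maps with extra marked points form a smooth cover of $\mathfrak M_B$, and on them $p_2$ is the forgetful map. Hence $p_2$ is flat and pulls back the virtual class to the virtual class.

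The morphism $p_1$ has the perfect relative obstruction theory given by the cohomology of $T^v$ on the source curve. The sequence $0\to T^v\to TX\to\pi^*TB\to0$ makes it compatible with the obstruction theories of $\Mc_X$ and $\mathfrak M_B$. By the functoriality of virtual pullbacks \cite[Section 4]{Ma},
\[
[\Mc_X]^{\rm vir}=p_1^!\,p_2^*\,[\Mc_B]^{\rm vir}.
\]

Write $[\Mc_B]^{\rm vir}$ as a combination of integral substacks $\mathcal Z$. The contribution of $\mathcal Z$ to \eqref{push} is a Chow class of dimension $\dim\mathcal Z-\nu$ supported on $\mathcal Z$. It vanishes for $\nu<0$. For $\nu=0$ it is a multiple of $[\mathcal Z]$. The multiple is the virtual count of stable sections over a general point $\sigma:C\to B$ of $\mathcal Z$.

This count depends only on the pointed curve $C$ and the $\Hs$-bundle $\sigma^*P$. It is constant in families of such data, because virtual pullback commutes with base change. Deformations of bundles on nodal curves are unobstructed, so we may smooth $C$. For $k=3$ the count then equals $(x_1*x_2*S_{\theta\cdot\beta_B},x_3)$, as above. \qed

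\end{document}
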